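# Free group factors and hyperbolic groups of conformal dimension less than two

Claude

*Autonomous unpublished manuscript*

**Introduction.**

Dykema [9] computed the free product of any two hyperfinite von Neumann algebras in terms of the interpolated free group factors $L(\mathbf F_r)$ of [10, 21]. For amenable groups $G$ and $H$ with $|G|,|H|\ge2$ and $|G|+|H|\ge5$ he obtained
$$L(G*H)\cong L\big(\mathbf F(2-|G|^{-1}-|H|^{-1})\big).$$
The isomorphism problem behind that work has now been settled: by [20], all the $L(\mathbf F_r)$, $1<r\le\infty$, are isomorphic (see also [24]). So there is a single free group factor, and one would like to know which groups produce it.

The classical examples split over finite subgroups. Shlyakhtenko [23] recently added the hyperbolic surface groups, which split over cyclic subgroups. The only one-ended examples we know of in the literature are Fuchsian. In this paper we give a criterion in terms of the geometry of the group at infinity.

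A hyperbolic group $\Gamma$ is *cubulated* if it acts properly and cocompactly on a CAT(0) cube complex. Its *conformal dimension* $\operatorname{Cdim}\partial\Gamma$ is the infimum of the numbers $Q$ such that $\partial\Gamma$ carries an Ahlfors $Q$-regular metric quasisymmetric to a visual metric. Our main result, Theorem 4.4, is the following.

> *Let $\Gamma$ be a nonelementary cubulated hyperbolic group with $\operatorname{Cdim}\partial\Gamma<2$. Then $\Gamma$ has a subgroup $\Gamma_0$ of finite index such that*
> $$L(G)\cong L(\mathbf F_2)$$
> *for every subgroup $G$ of finite index in $\Gamma_0$.*

The theorem applies to groups that admit no splitting over an amenable subgroup, even virtually. Examples are the fundamental groups of compact hyperbolic 3-manifolds with nonempty totally geodesic boundary, and infinitely many quasi-isometry classes of groups with Menger curve boundary.

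The constant 2 is sharp, and for two families we obtain a complete answer. A nonelementary convex cocompact Kleinian group has a finite index subgroup with factor $L(\mathbf F_2)$ if and only if it is not cocompact. Bourdon's lattice $\Gamma_{p,q}$ in a right-angled Fuchsian building has one if and only if $p\ge q+2$. We do not decide whether the passage to a finite index subgroup is necessary; see Remark 4.5.

The proof rests on an explicit automorphism of $L(G*\mathbf Z)$, attached to any exponentially decaying $\ell^2$-cocycle on a left-orderable group $G$. It is built from infinite ordered products of free unitaries, and it respects the relations of $G$ whatever they are. With enough cocycles, such automorphisms undo an amalgamation over a free subgroup of any rank. The hypothesis on the conformal dimension supplies the cocycles.

Several ideas come from elsewhere. Flows along cocycles of a free group are the tool of [20], and §3 adapts the argument given there. Deformations from $\ell^2$-cocycles of general groups were studied by Dabrowski [8], using free stochastic equations. The use of a free complement to remove an amalgamation follows [23]. The passage from functions on the boundary to cocycles is that of Bourdon and Pajot [7], and the acylindricity argument in 4.3 follows an idea of Linton [18].

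There are five sections. In §1 we construct the automorphism; in §2 we apply it to graphs of free groups, up to a free product with a free group; in §3 we remove that free group; in §4 we prove the main theorem; in §5 we treat Kleinian groups and buildings.

**§1. Notation and the basic automorphism.**

Groups are countable. Von Neumann algebras carry a faithful normal tracial state $\tau$, and homomorphisms between them preserve it. We identify $g\in G$ with the corresponding unitary of $L(G)$.

Functions in $\ell^2(G)$ are real valued, $\lambda$ is the left regular representation, and $\mathbf RG$ is the space of finitely supported functions. We write $\|h\|_\infty$ for the operator norm of convolution by $h$, so that $\|\xi*h\|_2\le\|\xi\|_2\|h\|_\infty$. A *cocycle* is a map $c:G\to\ell^2(G)$ with $c_{gh}=c_g+\lambda_gc_h$. A *length function* is a map $|\cdot|:G\to[0,\infty)$ with $|e|=0$, $|g^{-1}|=|g|$ and $|gh|\le|g|+|h|$.

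**Definition 1.1.** A cocycle $c$ is *tame* for a given length function if for every sufficiently small $\kappa>0$ there is a constant $C$ such that
$$\sum_{l\in G}c_g(l)^2e^{\kappa|l|}\le Ce^{\kappa|g|}\qquad(g\in G).\tag1$$

**Remark 1.2.**

(i) The tame cocycles for a fixed length function form a vector space. If $c$ is tame and $h\in\mathbf RG$, then $g\mapsto c_g*h$ is tame.

(ii) If $c$ is tame and $H\le G$, then $g\mapsto c_g1_H$ is a tame cocycle $H\to\ell^2(H)$ for the restricted length function. We call it the *projection* of $c$ to $H$.

(iii) Let $|\cdot|$ be the word length for a finite symmetric generating set. Suppose that for some $\kappa>0$ the left side of (1) is finite for each generator. Then $c$ is tame. To see this, write $\|\xi\|_{(\kappa)}^2=\sum_l\xi(l)^2e^{\kappa|l|}$, so that $\|\lambda_g\xi\|_{(\kappa)}\le e^{\kappa|g|/2}\|\xi\|_{(\kappa)}$. For a geodesic word $g=s_1\cdots s_n$ we have $c_g=\sum_j\lambda_{s_1\cdots s_{j-1}}c_{s_j}$. Summing a geometric series gives (1), for this $\kappa$ and for every smaller one.

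Until Theorem 1.6, fix a left-invariant total order on $G$. In the group $G*\langle y\rangle=G*\mathbf Z$ put $y_l=lyl^{-1}$ for $l\in G$. These are free Haar unitaries. Let $\mathcal B$ be the von Neumann algebra they generate. Then
$$L(G*\langle y\rangle)=\mathcal B\rtimes_\sigma G,\qquad \sigma_g(y_l)=y_{gl}.$$
Let $\mathcal B_{>l}$ be the unital subalgebra generated by $\{y_k\mid k>l\}$. For $t\in\mathbf R$ define $y_l^t$ using the principal branch of the argument. Then $y_l^sy_l^t=y_l^{s+t}$, the trace of $y_l^t$ is real, and $\|y_l^t-1\|_2\le2|t|$.

A *triangular family* is a family $U=(U_l)_{l\in G}$ of unitaries with $U_l\in\mathcal B_{>l}$. For such a family, $U_ly_lU_l^*$ is a Haar unitary free from $\mathcal B_{>l}$, and $\mathcal B_{>l}$ contains $U_ky_kU_k^*$ for all $k>l$. By induction on the size of a finite subfamily, the unitaries $U_ly_lU_l^*$ are free. Hence there is an endomorphism $\rho_U$ of $\mathcal B$ with
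$$\rho_U(y_l)=U_ly_lU_l^*.$$
It maps each $\mathcal B_{>l}$ into itself.

For $\xi\in\mathbf RG$ supported in $\{l_1>l_2>\cdots>l_r\}$, put
$$W(\xi)=y_{l_1}^{\xi(l_1)}y_{l_2}^{\xi(l_2)}\cdots y_{l_r}^{\xi(l_r)}.$$
Write $\xi_{>l}$ and $\xi_{<l}$ for the restrictions of $\xi$ to $\{k\mid k>l\}$ and $\{k\mid k<l\}$. Let $\gamma_\xi=\rho_U$, where $U_l=W(\xi_{>l})$.

**Lemma 1.3.** *The maps $W$ and $\gamma$ extend by continuity to $\ell^2(G)$. For $\xi,\eta\in\ell^2(G)$ and $g\in G$ we have*
$$\|W(\xi)-W(\eta)\|_2\le2\|\xi-\eta\|_2,\tag2$$
$$W(\xi+\eta)=\gamma_\xi(W(\eta))\,W(\xi),\qquad \gamma_{\xi+\eta}=\gamma_\xi\gamma_\eta,\tag3$$
$$\sigma_g(W(\xi))=W(\lambda_g\xi),\qquad\sigma_g\gamma_\xi=\gamma_{\lambda_g\xi}\sigma_g.\tag4$$
*In particular, each $\gamma_\xi$ is an automorphism.*

*Proof.* Suppose first that $\xi$ and $\eta$ are finitely supported. If $\xi=t\delta_l$, then $\gamma_\xi$ fixes $y_k$ for $k\ge l$ and conjugates $y_k$ by $y_l^t$ for $k<l$. Thus
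$$\gamma_\xi(W(\eta))\,y_l^t=W(\eta_{>l})\,y_l^{\eta(l)+t}\,W(\eta_{<l})=W(\xi+\eta).$$
Applying this to $\eta_{>k}$ gives $\gamma_\xi\gamma_\eta(y_k)=\gamma_{\xi+\eta}(y_k)$ for $k<l$. For $k\ge l$ that equality is immediate. So (3) holds for $\xi=t\delta_l$, and it follows for all $\xi\in\mathbf RG$ by induction on the size of the support.

For $s,t\in[-1,1]$ we have $1-st\le(1-s)+(1-t)$. Hence, by freeness,
$$\|W(\eta)-1\|_2^2=2-2\prod_l\tau(y_l^{\eta(l)})\le\sum_l\|y_l^{\eta(l)}-1\|_2^2\le4\|\eta\|_2^2.$$
Together with (3), this gives (2). The identities (4) hold because the order is left-invariant.

By (2), $W$ extends to a unitary valued map on $\ell^2(G)$, and we define $\gamma_\xi$ by the same formula as before. The map $(\xi,b)\mapsto\gamma_\xi(b)$ is jointly $\|\cdot\|_2$-continuous, so all the identities persist. ∎

A telescoping sum would bound $\|\rho_U(W(\xi))-W(\xi)\|_2$ by a weighted $\ell^1$-norm of $\xi$. Freeness gives a better estimate.

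**Lemma 1.4.** *Let $U$ be a triangular family and put $d_l=\|U_l-1\|_2$. Then for $\xi\in\ell^2(G)$,*
$$\|\rho_U(W(\xi))-W(\xi)\|_2\le3\Big(\sum_l\xi(l)^2d_l^2\Big)^{1/2}+8\sum_l\xi(l)^2d_l.$$

*Proof.* By (2) we may assume that $\xi$ is supported in a finite set $\{l_1>\cdots>l_r\}$. Let $W_j$ be the product of the first $j$ factors of $W(\xi)$. Put $X_j=\rho_U(W_j)^*W_j$ and $x_j=\|X_j-1\|_2$. Then $x_0=0$, and we must estimate $x_r$.

Fix $j\ge1$ and write $l=l_j$, $a=y_l^{\xi(l)}$ and $Y=U_l^*X_{j-1}$. Then $X_j=U_la^*Ya$. Both $Y$ and $U_l$ lie in $\mathcal B_{>l}$, which is free from $a$. Therefore
$$\tau(X_j)=\tau(a)^2\,\tau(YU_l)+(1-\tau(a)^2)\,\tau(Y)\tau(U_l).$$
Here $\tau(YU_l)=\tau(X_{j-1})$ and $1-\tau(a)^2\le\|a-1\|_2^2\le4\xi(l)^2$. Moreover,
$$|\tau(YU_l)-\tau(Y)\tau(U_l)|\le\|Y-1\|_2\|U_l-1\|_2\le(x_{j-1}+d_l)d_l.$$
Since $x_j^2=2-2\operatorname{Re}\tau(X_j)$, we get
$$x_j^2\le x_{j-1}^2+8\xi(l)^2(x_{j-1}+d_l)d_l.$$
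So $x=\max_jx_j$ satisfies $x^2\le8\sum_l\xi(l)^2d_l^2+8x\sum_l\xi(l)^2d_l$. Solving this quadratic inequality proves the lemma. ∎

**Lemma 1.5.** *Let $c$ be a tame cocycle, let $\varepsilon\in\mathbf R$, and let $V$ be the triangular family $V_g=W((\varepsilon c_g)_{>g})$. If $|\varepsilon|$ is small enough, then $\rho_V$ is an automorphism of $\mathcal B$.*

*Proof.* We must show that $\rho_V$ is onto. Define triangular families $U^{(n)}$, with endomorphisms $\rho_n=\rho_{U^{(n)}}$, by
$$U^{(0)}_g=V_g,\qquad U^{(n+1)}_g=\rho_n(V_g)^*V_g.$$
Then $\rho_{n+1}(y_g)=\rho_n(V_g)^*\rho_V(y_g)\rho_n(V_g)$. By induction, $\rho_n(\mathcal B)\subset\rho_V(\mathcal B)$ for all $n$.

Choose $\kappa>0$ and $C$ so that (1) holds for both $\kappa$ and $2\kappa$, and suppose that $3|\varepsilon|\sqrt C+8\varepsilon^2C\le\frac12$. We claim that
$$\|U^{(n)}_g-1\|_2\le2^{1-n}e^{\kappa|g|}\qquad(g\in G).$$
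This is clear for $n=0$. If it holds for $n$, then 1.4 and (1) give
$$\|U^{(n+1)}_g-1\|_2=\|\rho_n(V_g)-V_g\|_2\le2^{1-n}\big(3|\varepsilon|\sqrt C+8\varepsilon^2C\big)e^{\kappa|g|},$$
which proves the claim. Hence $y_g=\lim_n\rho_n(y_g)$ lies in $\rho_V(\mathcal B)$ for every $g$. ∎

**Theorem 1.6.** *Let $G$ be a left-orderable group and let $c$ be a tame cocycle on $G$. There is an automorphism $\alpha$ of $L(G*\langle y\rangle)$ with the following properties.*

(i) *$\alpha(y)=y$.*

(ii) *$\|\alpha(g)-y^tg\|_2\le2\|c_g-t\delta_e\|_2$ for all $g\in G$ and $t\in\mathbf R$.*

(iii) *Suppose $K\le G$ and $\zeta\in\ell^2(G)$ satisfy $c_k=\zeta-\lambda_k\zeta$ for all $k\in K$. Then there is a unitary $u$ with $\alpha(k)=uku^*$ for all $k\in K$.*

*Proof.* Let $n$ be a large integer and put $\xi_g=-c_g/n$ and $v_g=W(\xi_g)^*$. By (3) and (4), $\sigma'_g=\gamma_{\xi_g}\sigma_g$ is an action of $G$ on $\mathcal B$, and $v_{gh}=v_g\sigma'_g(v_h)$. Hence $\sigma''_g=\operatorname{Ad}(v_g)\sigma'_g$ is also an action. Since $W(\xi_g)=W((\xi_g)_{>g})\,y_g^{\xi_g(g)}\,W((\xi_g)_{<g})$, we have
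$$\sigma'_g(y)=\operatorname{Ad}\big(W((\xi_g)_{>g})\big)(y_g),\qquad \sigma''_g(y)=\operatorname{Ad}\big(W((\xi_g)_{<g})^*\big)(y_g).$$

Observe that $W(\eta)^*$ is the ordered product attached to $-\eta$ by the reversed order on $G$. So 1.5, applied to the given order and to the reversed one, shows that for large $n$ there are automorphisms $\rho'$ and $\rho''$ of $\mathcal B$ with
$$\rho'(y_g)=\sigma'_g(y),\qquad\rho''(y_g)=\sigma''_g(y).$$
Both fix $y$, and $\rho'\sigma_g=\sigma'_g\rho'$ and $\rho''\sigma_g=\sigma''_g\rho''$.

Put $\beta=\rho'^{-1}\rho''$ and $w_g=\rho'^{-1}(v_g)$. Then
$$w_{gh}=w_g\sigma_g(w_h),\qquad\beta\sigma_g=\operatorname{Ad}(w_g)\sigma_g\beta.$$
Therefore $\beta$ extends to an automorphism of $\mathcal B\rtimes_\sigma G$ with $\beta(g)=w_gg$. We take $\alpha=\beta^n$, and (i) is clear.

The unitary $y^{t/n}=W(-t\delta_e/n)^*$ is fixed by $\rho'$. So (2) gives
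$$\|\beta(g)-y^{t/n}g\|_2\le\tfrac2n\|c_g-t\delta_e\|_2.$$
Since $\beta$ fixes $y$, these errors add up under iteration, and (ii) follows.

For (iii), put $\zeta'=-\zeta/n$, so that $\zeta'=\xi_k+\lambda_k\zeta'$ for $k\in K$. By (3) and (4), $W(\zeta')=\sigma'_k(W(\zeta'))v_k^*$. With $u_0=\rho'^{-1}(W(\zeta'))^*$ this reads $w_k=u_0\sigma_k(u_0^*)$, that is, $\beta(k)=u_0ku_0^*$. Take $u=\beta^{n-1}(u_0)\cdots\beta(u_0)u_0$. ∎

**§2. Graphs of free groups.**

Recall that a cocycle on a free group may be prescribed arbitrarily on a basis.

**Definition 2.1.** A finitely generated free subgroup $K\le G$ is *detachable* in $G$ if, for some length function on $G$, every cocycle $K\to\mathbf RK$ extends to a tame cocycle $G\to\ell^2(G)$.

This property is preserved by isomorphisms of pairs $(G,K)$, in particular by conjugation.

**Lemma 2.2.** *Let $K$ be detachable in $G$. Let $P\le G$ be a subgroup such that $K'=K\cap P$ has finite index in $K$. Then $K'$ is detachable in $P$.*

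*Proof.* Let $d':K'\to\mathbf RK'$ be a cocycle. The function $f(x)=-d'_{x^{-1}}(e)$ on $K'$ satisfies $d'_k=f-\lambda_kf$. Choose a set $T\ni e$ of representatives for $K/K'$, and extend $f$ to $K$ by $f(qx)=f(x)$ for $q\in T$ and $x\in K'$.

Put $d_k=f-\lambda_kf$ for $k\in K$. If $k^{-1}q=q'k'$ with $q'\in T$ and $k'\in K'$, then $d_k(qx)=f(x)-f(k'x)$. So $d_k$ is finitely supported. Also $d_k1_{K'}=d'_k$ for $k\in K'$. Extend $d$ to a tame cocycle on $G$ and project it to $P$. The result extends $d'$. ∎

We will use amalgamated free products and HNN extensions of tracial von Neumann algebras [27, 26]. Given $\mathcal D\subset\mathcal N$ and an embedding $\theta:\mathcal D\to\mathcal N$, the HNN extension is generated by $\mathcal N$ and a unitary $t$ with $t^*xt=\theta(x)$ for $x\in\mathcal D$. Its trace vanishes on reduced words involving $t$.

The HNN extension depends only on the isomorphism class of the triple $(\mathcal N,\mathcal D,\theta)$. It does not change when $\theta$ is replaced by $\operatorname{Ad}(u)\theta$ for a unitary $u\in\mathcal N$, since one may replace $t$ by $tu^*$. For group algebras, both constructions give the algebra of the corresponding group.

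**Proposition 2.3.** *Let $P$ be left-orderable, and let $K$ be a detachable subgroup of rank $r$.*

(i) *If $P=H*_KH'$, then $L(P*\mathbf F_r)\cong L(H*H')$.*

(ii) *If $P$ is an HNN extension $\langle H,t\mid t^{-1}kt=\theta(k),\ k\in K\rangle$, then $L(P*\mathbf F_r)\cong L(H*\mathbf Z)$.*

*Proof.* Let $k_1,\dots,k_r$ be a basis of $K$ and let $z_1,\dots,z_r$ be a basis of $\mathbf F_r$. Choose tame cocycles $c^i$ on $P$ with $c^i_{k_j}=\delta_{ij}\delta_e$.

Apply 1.6 to the projection of $c^i$ to $H$, with $z_i$ in the role of $y$. Extend the resulting automorphism to an automorphism $\alpha_i$ of $\mathcal N=L(H*\mathbf F_r)$ that fixes every $z_j$. By 1.6(ii), $\alpha_i(k_i)=z_ik_i$, and $\alpha_i(k_j)=k_j$ for $j\ne i$. Let $\nu$ be the automorphism that fixes $H$ and sends each $z_i$ to $z_ik_i^{-1}$. Then $\beta=\nu\alpha_1\cdots\alpha_r$ satisfies
$$\beta(k_i)=z_i\qquad(1\le i\le r).$$

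(i) We have $L(P*\mathbf F_r)=\mathcal N*_{L(K)}L(H')$. By means of $\beta$, this is isomorphic to the amalgamated free product in which $k_i\in H'$ is identified with $z_i\in\mathcal N$. That is the algebra of $(H*\mathbf F_r)*_{\mathbf F_r}H'=H*H'$.

(ii) Put $\zeta=c^i_{t^{-1}}$. For $k\in K$, the cocycle identity gives
$$c^i_{\theta(k)}=\zeta-\lambda_{\theta(k)}\zeta+\lambda_{t^{-1}}c^i_k.$$
The last term is supported in $t^{-1}K$, which is disjoint from $H$. So 1.6(iii) applies to the projection of $c^i$, the subgroup $\theta(K)$ and the vector $\zeta1_H$.

Thus each $\alpha_i$ agrees on $\theta(K)$ with an inner automorphism, and the same is then true of $\beta$. Say $\beta(\theta(k))=u\theta(k)u^*$. Then $L(P*\mathbf F_r)$ is isomorphic to the HNN extension of $\mathcal N$ along the embedding of $L(\mathbf F_r)$ given by $z_i\mapsto u\theta(k_i)u^*$. We may drop $u$. What remains is the algebra of the group
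$$\langle H,z_1,\dots,z_r,t\mid t^{-1}z_it=\theta(k_i)\rangle=H*\langle t\rangle.\qquad∎$$

**Theorem 2.4.** *Let the left-orderable group $G$ be the fundamental group of a finite graph of finitely generated free groups. If every edge group is detachable in $G$, then*
$$L(G*\mathbf F_m)\cong L(\mathbf F_n)$$
*for some integers $m,n\ge0$.*

*Proof.* We use induction on the number of edges. If there are none, $G$ is free. Otherwise, removing an edge exhibits $G$ as an amalgamated free product or an HNN extension over that edge group. The pieces are the fundamental groups of the remaining components. By 2.2 they satisfy the hypothesis, so the conclusion holds for them. It then holds for $G$ by 2.3. ∎

The proof gives $n-m=1-\chi(G)$. This is the value that additivity of the free dimension of [9] would predict.

**§3. Absorbing a free generator.**

The arguments of this section are adapted from [20], with Theorem 1.6 in place of the flow used there.

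**Lemma 3.1.** *Let $K$ be a free group with a basis containing three distinct elements $a,b,b'$. Let $d$ be the cocycle with $d_a=\delta_e$ that vanishes on the rest of the basis. For every $\varepsilon>0$ there are $w\in K$ and $h\in\mathbf RK$ such that*
$$\|h\|_\infty<\varepsilon,\qquad\|d_w*h-\delta_e\|_2<\varepsilon.$$

*Proof.* Put $x_j=b^jb'b^{-j}a$ and $p_j=x_1\cdots x_ja^{-1}$. The elements $a$ and $b^jb'b^{-j}$ $(j\ge1)$ are free. By Nielsen transformations, so are $p_1,\dots,p_m$.

For $w=x_1\cdots x_m$ we have $d_w=p_1+\cdots+p_m$. Call this element $T$. Then $\|T\|_\infty\le2\sqrt m$ by [2]. By the free central limit theorem [27], the distribution of $S=TT^*/m$ tends to the free Poisson law $\pi$ on $[0,4]$, which has no atom at $0$.

Choose a real polynomial $q$ with $\int(tq(t)-1)^2\,d\pi(t)<\varepsilon^2$, and let $h=T^*q(S)/m$. Then $\|h\|_\infty\le2m^{-1/2}\max_{[0,4]}|q|$ and $Th=Sq(S)$. Both inequalities hold when $m$ is large. ∎

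**Theorem 3.2.** *If the left-orderable group $G$ has a detachable subgroup of rank at least three, then $L(G)\cong L(G*\mathbf F_m)$ for every $m\ge1$.*

*Proof.* It suffices to treat $m=1$. Let $\mathcal M=L(G)$ and $\mathcal N=L(G*\langle y\rangle)$.

**Claim 3.2a.** *There are automorphisms $\beta_j$ of $\mathcal N$ such that $\|\beta_j(x)-x\|_2\to0$ for all $x\in\mathcal M$, and $\operatorname{dist}_{\|\cdot\|_2}(z,\beta_j(\mathcal M))\to0$ for all $z\in\mathcal N$.*

Extend the cocycle $d$ of 3.1 to a tame cocycle $c$ on $G$. Take $w$ and $h$ from 3.1 with $\varepsilon=1/j$. Apply 1.6 to the tame cocycle $g\mapsto c_g*h$. We get an automorphism $\alpha$ with
$$\|\alpha(g)-g\|_2\le2\|c_g\|_2/j\quad(g\in G),\qquad\|\alpha(w)-yw\|_2\le2/j.$$
Let $\nu$ fix $G$ and send $y$ to $yw^{-1}$, and put $\beta_j=\nu\alpha$. Then $\beta_j(g)\to g$ for all $g\in G$, which gives the first assertion. Moreover, $y$ is within $2/j$ of the unitary $\beta_j(w)\in\beta_j(\mathcal M)$. So the second assertion holds for every element of $G*\langle y\rangle$, and hence on all of $\mathcal N$. This proves the claim.

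Fix $\|\cdot\|_2$-dense sequences $(x_i)$ in $\mathcal M$ and $(z_i)$ in $\mathcal N$. Starting from $\theta_0=\mathrm{id}$ and $X_0=\emptyset$, we choose automorphisms $\theta_n$ of $\mathcal N$ and finite sets $X_n\subset\mathcal M$ such that

- $X_n\supset X_{n-1}\cup\{x_n\}$;
- $\|\theta_n(x)-\theta_{n-1}(x)\|_2<2^{-n}$ for $x\in X_{n-1}$;
- each of $z_1,\dots,z_n$ is within $2^{-n}$ of $\theta_n(X_n)$.

To do this, apply the claim to $X_{n-1}$ and to the elements $\theta_{n-1}^{-1}(z_i)$, $i\le n$, and take $\theta_n=\theta_{n-1}\beta_j$ with $j$ large.

The restrictions of the $\theta_n$ to $\mathcal M$ converge pointwise in $\|\cdot\|_2$ to a trace-preserving $*$-homomorphism $\theta:\mathcal M\to\mathcal N$. For every $n\ge i$, the element $z_i$ is within $2^{1-n}$ of $\theta(\mathcal M)$. So $\theta$ is onto. ∎

**§4. Hyperbolic groups.**

Throughout this section, $\Gamma$ is a nonelementary hyperbolic group with $\operatorname{Cdim}\partial\Gamma<2$. We fix a finite symmetric generating set $S$, with word length $|\cdot|$. The first lemma is a weighted form of a construction in [7].

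**Lemma 4.1.** *Let $Z\subset\partial\Gamma$ be closed and let $\psi_0:Z\to\mathbf R$ be locally constant. There are $F:\Gamma\to\mathbf R$ and $\kappa_0>0$ with the following properties.*

(i) *$\sum_{x\in\Gamma}\sum_{s\in S}|F(x)-F(xs)|^2e^{\kappa_0|x|}<\infty$.*

(ii) *If $x_n\in\Gamma$ converges to $z\in Z$, then $F(x_n)=\psi_0(z)$ for all large $n$.*

*Proof.* Let $d$ be a visual metric with parameter $\epsilon$. Let $d'$ be a metric quasisymmetric to $d$ and Ahlfors $Q$-regular, with $Q<2$, and let $\mu$ be its Hausdorff $Q$-measure. The function $\psi_0$ has finitely many level sets, and they are compact. So it extends to a $d'$-Lipschitz function $\psi$ on $\partial\Gamma$ that is locally constant near $Z$.

Every $x\in\Gamma$ lies within a uniformly bounded distance of a geodesic ray from $e$. Let $\omega_x$ be the endpoint of such a ray, and set $F(x)=\psi(\omega_x)$. If $x_n\to z$ then $\omega_{x_n}\to z$, which gives (ii).

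Let $O(x)$ be the $d$-ball of radius $C_0e^{-\epsilon|x|}$ about $\omega_x$. By hyperbolicity we can choose $C_0$ so that $\omega_{xs}\in O(x)$ for all $x\in\Gamma$ and $s\in S$. A ray from $e$ to a point of $O(x)$ passes uniformly close to $x$. Hence the balls $O(x)$ with $|x|=n$ have multiplicity bounded independently of $n$.

Put $R(x)=\sup\{d'(\omega_x,z)\mid z\in O(x)\}$. Below, $C$ denotes various constants independent of $x$ and $n$. We have
$$|F(x)-F(xs)|\le CR(x).$$
By quasisymmetry, $O(x)$ contains the $d'$-ball of radius $R(x)/C$ about $\omega_x$. Thus $R(x)^Q\le C\mu(O(x))$, and so
$$\sum_{|x|=n}R(x)^Q\le C.$$

Since $\partial\Gamma$ is compact and uniformly perfect, the identity map from $d$ to $d'$ is Hölder continuous [14, Chapter 11]. Hence $R(x)\le Ce^{-b|x|}$ for some $b>0$. It follows that
$$\sum_{|x|=n}R(x)^2\le Ce^{-(2-Q)bn}.$$
So (i) holds whenever $0<\kappa_0<(2-Q)b$. ∎

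A function $F$ satisfying 4.1(i) defines a cocycle on $\Gamma$ by
$$b_g(l)=F(l^{-1})-F(l^{-1}g).\tag5$$
For every $g\in\Gamma$ we have $\sum_lb_g(l)^2e^{\kappa_0|l|}<\infty$.

A subgroup is *separable* if it is an intersection of subgroups of finite index. The next result is an analogue of M. Hall's theorem that a finitely generated subgroup of a free group is a free factor in a subgroup of finite index.

**Proposition 4.2.** *Let $K\le\Gamma$ be a finitely generated free subgroup that is quasiconvex and separable. Then $K$ is detachable in some subgroup $G\supset K$ of finite index in $\Gamma$.*

*Proof.* We may assume that $K$ is nontrivial. Let $k_1,\dots,k_r$ be a basis, and let $d^i$ be the cocycle on $K$ with $d^i_{k_j}=\delta_{ij}\delta_e$. The function $F_i^0(x)=-d^i_x(e)$ satisfies
$$d^i_k(l)=F^0_i(l^{-1})-F^0_i(l^{-1}k)\qquad(k,l\in K).$$
It is therefore constant on each side of the edge $\{e,k_i\}$ of the Cayley tree of $K$. So it defines a locally constant function on $\partial K$, which by quasiconvexity we identify with a closed subset of $\partial\Gamma$.

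Let $F_i$ be the function given by 4.1. By 4.1(ii) and compactness, $F_i$ agrees with $F_i^0$ at all but finitely many points of $K$. Changing those finitely many values, we may assume that $F_i|_K=F_i^0$. Let $b^i$ be the cocycle (5) of $F_i$. Then the functions
$$E_{ji}=b^i_{k_j}-\delta_{ij}\delta_e$$
vanish on $K$. We remove these errors by passing to a subgroup in which they are small.

Choose $\kappa_0$ that works for all the $F_i$, and put $\kappa=\kappa_0/4$. For $h:\Gamma\to\mathbf R$, let $N(h)\in[0,\infty]$ be the operator norm of convolution by the nonnegative function $l\mapsto e^{\kappa|l|}|h(l)|$. The operator norm is monotone on nonnegative functions, and the weight is submultiplicative. Hence $\mathcal A=\{h\mid N(h)<\infty\}$ is a unital Banach algebra under convolution. Hyperbolic groups have the rapid decay property [13], so
$$\|e^{\kappa|\cdot|}h\|_2\le N(h)\le C\|e^{2\kappa|\cdot|}h\|_2.\tag6$$

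By (6), every $b^i_g$ lies in $\mathcal A$, and there is a finite set $\Phi\subset\Gamma\setminus K$ such that
$$N(E_{ji}1_{\Gamma\setminus\Phi})<\frac1{2r}\qquad(1\le i,j\le r).$$
By separability, there is a finite index subgroup $G\supset K$ that is disjoint from $\Phi$. Let $\mathcal A_G$ be the closed subalgebra of functions supported in $G$, and consider the matrix
$$J=(b^i_{k_j}1_G)_{j,i}\in M_r(\mathcal A_G).$$
The entries of $J-1$ have norm less than $1/(2r)$. So $J$ is invertible in $M_r(\mathcal A_G)$. Define
$$c^i_g=\sum_j(b^j_g1_G)*(J^{-1})_{ji}\qquad(g\in G).$$
These are cocycles on $G$ with values in $\mathcal A_G$, and $c^i_{k_j}=\delta_{ij}\delta_e$.

The word length of $G$ is bounded by a constant multiple of $|\cdot|$. By (6) and 1.2(iii), each $c^i$ is therefore tame for the word length of $G$. Finally, any cocycle $d:K\to\mathbf RK$ is extended by $g\mapsto\sum_ic^i_g*d_{k_i}$, which is tame by 1.2(i). ∎

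To find a suitable splitting we use the following known results.

(a) A cubulated hyperbolic group is virtually compact special [1]. Hence it is virtually torsion-free and its quasiconvex subgroups are separable [12].

(b) The cohomological dimension of a torsion-free hyperbolic group is one more than the topological dimension of its boundary [4].

(c) For $k\ge2$, the $\ell^p$-cohomology of a nonelementary hyperbolic group vanishes in degree $k$ when $p>\max\{1,\operatorname{Cdim}/(k-1)\}$ [6].

(d) A virtually compact special hyperbolic group of rational cohomological dimension at most 2, whose second $\ell^2$-Betti number vanishes, has a finite index subgroup that maps onto $\mathbf Z$ with free kernel, provided it is infinite [17]. The kernel may have infinite rank.

(e) A finitely generated group that maps onto $\mathbf Z$ with free kernel is an HNN extension of a finitely generated free group $H$, in which one of the two associated subgroups is a free factor of $H$ [11].

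(f) Consider a finite graph of hyperbolic groups with quasi-isometrically embedded edge groups. If all sufficiently long paths in its Bass–Serre tree have trivial stabilizer, then its fundamental group is hyperbolic and the vertex groups are quasiconvex [16].

**Proposition 4.3.** *If $\Gamma$ is cubulated, then it has a left-orderable subgroup $\Lambda$ of finite index that is an HNN extension of a finitely generated free group over a quasiconvex subgroup of $\Gamma$.*

*Proof.* Topological dimension is at most Hausdorff dimension, so $\dim\partial\Gamma\le1$. By (a) and (b), $\Gamma$ virtually has cohomological dimension at most 2. By (c) with $p=k=2$, its second $\ell^2$-Betti number vanishes. So (d) gives a finite index subgroup $\Lambda$ that maps onto $\mathbf Z$ with free kernel. It is left-orderable, being an extension of left-orderable groups.

By (e), $\Lambda$ is an HNN extension of a finitely generated free group $H$ over a free factor $A$ of $H$. By (f), it suffices to bound the length of the geodesic paths in the Bass–Serre tree that have nontrivial pointwise stabilizer.

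Orient the edges invariantly, so that the stabilizer of an edge sits in the stabilizer of its initial vertex as $A$ sits in $H$. Free factors are malnormal. Hence a nontrivial element fixes at most one edge leaving any given vertex. A path with nontrivial stabilizer is therefore a union of at most two directed paths, and it is enough to consider directed paths.

**Claim 4.3a.** *If there are arbitrarily long directed paths with nontrivial stabilizer, then $\Lambda$ contains an ascending HNN extension of a nontrivial finitely generated free group.*

Recall that a *free factor system* of a free group consists of the conjugates of finitely many nontrivial subgroups $D_1,\dots,D_k$ such that $D_1*\cdots*D_k$ is a free factor. Fix an edge $f$ with stabilizer $A$ and terminal vertex $v$. Let $\mathcal D_n$ be the set of nontrivial stabilizers of directed paths of length $n$ that begin with $f$.

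We show by induction that $\mathcal D_n$ is a free factor system of $A$. This is clear for $n=1$. Suppose it holds for $n$. The edges leaving $v$ form a single orbit of $\operatorname{Stab}(v)$, and their stabilizers are free factors. So the nontrivial stabilizers of directed paths of length $n$ from $v$ form a free factor system of $\operatorname{Stab}(v)$. By the Kurosh theorem, their nontrivial intersections with the subgroup $A\le\operatorname{Stab}(v)$ form a free factor system of $A$. This system is $\mathcal D_{n+1}$.

Each member of $\mathcal D_{n+1}$ lies in a member of $\mathcal D_n$. The number $\sum_i(2\operatorname{rank}D_i-1)$ decreases whenever the system changes. So $\mathcal D_n$ is eventually equal to a fixed system $\mathcal D$, which is nonempty by assumption.

A member of $\mathcal D$ fixes exactly one directed path of each length beginning with $f$, hence exactly one such directed ray. Conversely, if a directed ray beginning with $f$ has nontrivial stabilizer, that stabilizer belongs to $\mathcal D$, since nested members of $\mathcal D$ are equal. So directed rays with nontrivial stabilizer exist, and they form finitely many $\Lambda$-orbits.

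Among the subrays of one such ray we can therefore find a ray $R$, and an element $g\in\Lambda$, such that $gR$ is a proper subray of $R$. The pointwise stabilizer $D$ of $R$ is nontrivial, finitely generated and free, and $D\subset gDg^{-1}$. The elements of $\bigcup_ng^nDg^{-n}$ fix vertices, while nontrivial powers of $g$ do not. Hence
$$P=\langle D,g\rangle=\Big(\bigcup_ng^nDg^{-n}\Big)\rtimes\langle g\rangle.$$
This proves the claim.

It remains to rule out such a subgroup $P$. It is torsion-free and not cyclic, so as a subgroup of a hyperbolic group it is nonamenable. It is the fundamental group of the mapping torus of a self-map of a finite graph, so its first $\ell^2$-Betti number vanishes [19]. By [3], every cocycle $P\to\ell^2(P)$ is then a coboundary.

Apply 4.1 to the two fixed points of $g$ in $\partial\Gamma$. We get a function $F$ with $F(g^n)=1$ and $F(g^{-n})=0$ for all large $n$. The projection to $P$ of the cocycle (5) is a coboundary, so $F|_P$ is the sum of a constant and an element of $\ell^2(P)$. This contradicts the values of $F$ on the powers of $g$. ∎

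**Theorem 4.4.** *Let $\Gamma$ be a nonelementary cubulated hyperbolic group with $\operatorname{Cdim}\partial\Gamma<2$. There is a subgroup $\Gamma_0$ of finite index in $\Gamma$ such that $L(G)\cong L(\mathbf F_2)$ for every subgroup $G$ of finite index in $\Gamma_0$.*

*Proof.* Let $\Lambda$ be as in 4.3, with edge group $A$. Since $\Gamma$ is nonelementary, it contains a quasiconvex free subgroup $K$ of rank three. By (a) and 4.2, there are finite index subgroups $G_1$ and $G_2$ of $\Gamma$ such that $A$ is detachable in $G_1$ and $K$ is detachable in $G_2$. Let $\Gamma_0$ be the intersection of all conjugates of $\Lambda\cap G_1\cap G_2$, and let $G$ have finite index in $\Gamma_0$.

The group $G$ is left-orderable. It acts on the Bass–Serre tree of $\Lambda$ without inversions and with finite quotient. So it is the fundamental group of a finite graph of finitely generated free groups, with edge groups of the form $G\cap gAg^{-1}$.

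The subgroup $gAg^{-1}$ is detachable in $gG_1g^{-1}$, which contains $G$. By 2.2, every edge group is detachable in $G$. Likewise $K\cap G$ is detachable in $G$, and its rank is at least three. Theorems 3.2 and 2.4 now give
$$L(G)\cong L(G*\mathbf F_m)\cong L(\mathbf F_n)$$
for some $m$ and $n$. Since $G$ is nonamenable, $n\ge2$, and $L(\mathbf F_n)\cong L(\mathbf F_2)$ by [20]. ∎

**Remark 4.5.** Let $d=[\Gamma:\Gamma_0]$. The basic construction embeds $L(\Gamma)$ in
$$M_d\otimes L(\Gamma_0)\cong L(\mathbf F(1+d^{-2}))\cong L(\mathbf F_2).$$
So $L(\Gamma)$ itself always embeds in the free group factor. If $\Gamma$ has infinite conjugacy classes, it is a subfactor of index $d$. Thus either $L(\Gamma)\cong L(\mathbf F_2)$, or $L(\mathbf F_2)$ has a finite index subfactor that is not a free group factor. We know of no subfactor of the latter kind.

**§5. Kleinian groups and buildings.**

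In the converse direction we use the following fact. If $G$ is infinite, finitely presented and residually finite, and its first $\ell^2$-Betti number $\beta_1^{(2)}(G)$ vanishes, then $L(G)$ is strongly 1-bounded [22]. In that case $L(G)\not\cong L(\mathbf F_2)$ by [15]. These hypotheses on $G$ pass to subgroups of finite index.

**Corollary 5.1.** *Let $\Gamma<\mathrm{PSL}_2(\mathbf C)$ be a nonelementary convex cocompact Kleinian group. Then $\Gamma$ has a finite index subgroup $G$ with $L(G)\cong L(\mathbf F_2)$ if and only if $\Gamma$ is not cocompact.*

*Proof.* Suppose $\Gamma$ is not cocompact. The spherical metric on its limit set is quasisymmetric to a visual metric on $\partial\Gamma$, and it is Ahlfors regular of dimension less than 2 [25]. The group is cubulated by [28]. So 4.4 applies. If $\Gamma$ is cocompact, then $\beta_1^{(2)}(\Gamma)=0$, and the fact above applies. ∎

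Cocompact Kleinian groups are cubulated and have conformal dimension exactly 2. So the strict inequality in 4.4 cannot be relaxed.

For $p\ge5$ and $q\ge3$, let
$$\Gamma_{p,q}=\langle s_i\ (i\in\mathbf Z/p\mathbf Z)\mid s_i^q=1,\ s_is_{i+1}=s_{i+1}s_i\rangle.$$
This is a uniform lattice in a right-angled Fuchsian building. It is hyperbolic and residually finite, and its boundary is the Menger curve.

**Corollary 5.2.** *The group $\Gamma_{p,q}$ has a finite index subgroup $G$ with $L(G)\cong L(\mathbf F_2)$ if and only if $p\ge q+2$.*

*Proof.* The building subdivides into a CAT(0) square complex, so $\Gamma_{p,q}$ is cubulated. By [5], its conformal dimension is
$$Q=1+\frac{\log(q-1)}{\operatorname{arccosh}\big((p-2)/2\big)}.$$
Comparing $q-1+(q-1)^{-1}$ with $p-2$, we find that $Q<2$ if $p\ge q+2$, and that $Q>2$ if $p\le q+1$.

In the first case, 4.4 applies. For the second case, recall that the first $\ell^s$-cohomology of these groups vanishes for $1<s<Q$ [7]. Hence $\beta_1^{(2)}(\Gamma_{p,q})=0$, and no finite index subgroup has factor $L(\mathbf F_2)$. ∎

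In both families, the free group factor appears exactly when $1+\beta_1^{(2)}(\Gamma)>1$. For the free products of amenable groups treated in [9], the number $1+\beta_1^{(2)}$ is the free dimension.
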